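# How small can a fibre of a word map on a $p$-group be?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Evaluate a group word at independent, uniformly random elements of a finite $p$-group $G$. Nikolov and Segal showed that every value that occurs has probability at least $p^{-|G|}$, however many variables the word has. The Amit–Ashurst conjecture asserts that the right bound is $1/|G|$. We determine the true order of magnitude, and we decide the conjecture in class two.

1. The Nikolov–Segal bound has the right shape. For every prime $p$ there are arbitrarily large $p$-groups in which a word takes some value with positive probability at most $\exp(-|G|^{1/(700p)})$.
2. The conjecture fails in nilpotency class two, for every prime. For $2$-groups whose Jennings series has length two, the correct bound is $|G|^{-2}$, and the exponent $2$ is optimal.

We also show that the identity can have probability as small as $\exp(-\exp((\log|G|)^{1/2-o(1)}))$. Our approach treats the powers of the augmentation ideal as a degree filtration, following Blasiak, Church, Cohn, Grochow and Umans.

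## 1. Introduction

A word $w$ in $k$ variables defines a map $G^k\to G$ on every group $G$. If $G$ is finite and abelian, this map is a homomorphism, so every nonempty fibre has density at least $1/|G|$. In other groups a word with many variables can have far smaller fibres. Nikolov and Segal [NS] proved that the densities of the nonempty fibres stay bounded away from zero, as $w$ varies, exactly when $G$ is nilpotent. A finite nilpotent group is a direct product of $p$-groups, and for a $p$-group their bound is $p^{-|G|}$.

This bound has been expected to be very far from the truth. Amit conjectured that in a nilpotent group the fibre of the identity has density at least $1/|G|$ (see [Ab]). Ashurst [As] conjectured the same for every nonempty fibre. The Amit–Ashurst conjecture has been open even in class two, where Amit's conjecture is a theorem.

We obtain the following answers.

1. **The general case.** The smallest positive density in a group of order at most $p^n$ is $\exp(-p^{\Theta(n)})$, for each fixed $p$ (Theorem 4.1). So the Nikolov–Segal bound can be improved only by replacing $|G|$ with a power of $|G|$. The examples are congruence subgroups of $\mathrm{SL}_2(\mathbb Z/p^m\mathbb Z)$.

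2. **Class two.** A product of commutators can have a nonempty fibre of density at most $|G|^{-4/3+o(1)}$ for odd $p$, and $|G|^{-2+o(1)}$ for $p=2$ (Theorem 5.1). The second exponent is optimal among groups of Jennings length two.

3. **The identity.** Its fibre can have density $\exp(-\exp((\log|G|)^{1/2-o(1)}))$ (Theorem 6.1). This excludes Amit's bound and every quasipolynomial weakening of it. Among groups of order $p^n$ and exponent $p$, with $p$ large compared with $n$, the smallest density is $p^{-\Theta(n^2)}$ (Appendix A).

We do not determine the order of magnitude for the identity in general $p$-groups, or the exact exponent in class two for odd $p$.

### 1.1. Techniques

Blasiak, Church, Cohn, Grochow and Umans [BCCGU] extended the polynomial method to nonabelian $p$-groups in order to study matrix multiplication. They let the powers of the augmentation ideal $I\subseteq\mathbb F_p[G]$ play the role of degree, and they read off dimensions from the $p$-degrees $r_1,r_2,\dots$ of $G$. Their argument depends on the typical degree of a basis monomial. Ours depends on the largest degree.

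The filtration shows that the indicator function of a fibre is a polynomial of degree at most $(p-1)\sum_j jr_j$. This gives the lower bound $p^{-\sum_j jr_j}$, whereas the conjectured bound is $p^{-\sum_j r_j}$. The difference tells us what to build. A coordinate of weight $j$ imposes an equation of degree $j$, and such an equation can determine up to $j$ unknowns.

In class two we arrange for almost every central coordinate to determine more than one unknown. In $\mathrm{SL}_2(\mathbb Z/p^m\mathbb Z)$ the weights grow exponentially. There we construct a word that counts how many of exponentially many independent events occur, and a single digit of the count forces all of them.

### 1.2. Related work

Amit's conjecture was proved in class two by Levy [Le] and by Iñiguez and Sangroniz [IS]. For arbitrary fibres, Camina, Iñiguez and Thillaisundaram [CIT] proved the bound $|G|^{-2}$ for groups of class two and odd order. They also proved the conjectured bound in class two for words in two variables. Further cases of the Amit–Ashurst conjecture appear in [CCT, KK, HTV].

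Our lower bound refines that of [NS], and it is close to the description of programs over $p$-groups by polynomials in [BST]. The main contribution here is the constructions, which borrow several ingredients:

- Proposition 4.2 is an inversion of the Baker–Campbell–Hausdorff formula in the manner of Lazard [La], with control of denominators.
- Lemma 4.3 is a central identity of the kind studied by Razmyslov [Ra].
- The polynomial $\theta$ in Section 4.3 is a modulus-amplifying polynomial, as in [BT].
- The forms in Section 6.2 are those of Arkhipov and Karatsuba [AK]; see also [LM]. We include a proof because we need to track the modulus.

## 2. Preliminaries

### 2.1. Words and their fibres

Let $P_w(g)$ be the probability that $w$ takes the value $g$ at independent uniform elements of $G$. Define
$$\beta(G)=\inf\{P_w(g):P_w(g)>0\},\qquad \alpha(G)=\inf_w P_w(1),$$
where $w$ ranges over words in any number of variables. Then $\beta(G)\le\alpha(G)$. The Amit–Ashurst conjecture says that $\beta(G)\ge1/|G|$ for nilpotent $G$, and Amit's conjecture says that $\alpha(G)\ge 1/|G|$.

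We write $v$ for the $p$-adic valuation and $\mathbb Z_p$ for the $p$-adic integers. Group commutators are $(g,h)=ghg^{-1}h^{-1}$, and ring commutators are $[a,b]=ab-ba$. They are related by
$$(1+a,\,1+b)=1+[a,b]\,(1+a)^{-1}(1+b)^{-1}.\tag{2.1}$$

### 2.2. The Jennings series

Let $|G|=p^n$. The *Jennings series* is defined by $\Gamma_1=G$ and $\Gamma_j=(G,\Gamma_{j-1})\,\Gamma_{\lceil j/p\rceil}^{\,p}$. Its *length* is the largest $j$ with $\Gamma_j\ne1$. Each quotient $\Gamma_j/\Gamma_{j+1}$ is an $\mathbb F_p$-vector space, and its dimension $r_j$ is the $j$th *$p$-degree*. Put
$$s(G)=\sum_j jr_j .$$

Let $g_1,\dots,g_n$ be lifts of bases of the successive quotients, and set $d_i=j$ if $g_i$ comes from the $j$th quotient. Every element of $G$ is uniquely $g_1^{a_1}\cdots g_n^{a_n}$ with $0\le a_i<p$.

**Theorem 2.1** (Jennings [J]). *The products $\mathbf x^{\mathbf m}=(g_1-1)^{m_1}\cdots(g_n-1)^{m_n}$ with $0\le m_i<p$ and $\sum_i d_im_i\ge j$ form a basis of $I^j$. In particular, $I^j=0$ exactly when $j>(p-1)s(G)$.*

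Lazard's formula $\Gamma_j=\prod_{ip^h\ge j}\gamma_i(G)^{p^h}$ [DDMS, Chapter 11] shows that a group of class $c$ and exponent $p^e$ has Jennings length at most $cp^{e-1}$.

### 2.3. Polynomials

We use the minimum distance of Reed–Muller codes in the following form.

**Theorem 2.2** ([KLP]). *Let $s$ be a nonnegative integer. A nonzero function $\mathbb F_p^N\to\mathbb F_p$ given by a polynomial of degree at most $(p-1)s$ is nonzero on at least a $p^{-s}$ fraction of its domain.*

## 3. A polynomial method for fibres

**Theorem 3.1.** *Every finite $p$-group satisfies $\beta(G)\ge p^{-s(G)}$.*

*Proof.* Let $w$ have $k$ variables, and identify $G^k$ with $\mathbb F_p^{nk}$ using the exponents $a_i$. Let $\mathcal F$ be the span of all functions $\mathbb F_p^{nk}\to\mathbb F_p[G]$ of the form $a\mapsto Q(a)z$, where $z\in I^j$ and $\deg Q\le j$ for some $j\ge0$. Since $I^iI^j\subseteq I^{i+j}$, the space $\mathcal F$ is closed under pointwise multiplication.

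Each variable of $w$ belongs to $\mathcal F$, because
$$g_1^{a_1}\cdots g_n^{a_n}=\sum_{\mathbf m}\binom{a_1}{m_1}\cdots\binom{a_n}{m_n}\mathbf x^{\mathbf m},$$
and the coefficient of $\mathbf x^{\mathbf m}$ has degree $\sum m_i\le\sum d_im_i$. Inverses in $G$ are positive powers, so $w\in\mathcal F$.

Now take the coefficient of a fixed $g\in G$ in $w$. This is the indicator function of the fibre over $g$. By Theorem 2.1 it has degree at most $(p-1)s(G)$, and Theorem 2.2 applies. ∎

**Corollary 3.2.** *Every finite $p$-group satisfies $\beta(G)\ge p^{-|G|}$. If its Jennings length is $\ell$, then $\beta(G)\ge|G|^{-\ell}$. If it has exponent $p$ and order $p^n$, then $\beta(G)\ge p^{-n^2}$.*

*Proof.* The nonzero powers of $I$ strictly decrease, so $(p-1)s(G)<|G|$. Also $s(G)\le\ell n$. In exponent $p$, the length $\ell$ is at most the class, which is at most $n$. ∎

**Example 3.3.** If $G$ is elementary abelian, then $s(G)=n$, and Theorem 3.1 gives the exact value $1/|G|$.

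**Example 3.4.** If $G$ is cyclic, then $s(G)=1+p+\dots+p^{n-1}$, although $\beta(G)=1/|G|$. So large weights alone do not produce small fibres. The next section shows that they do in a group with enough commutators.

## 4. Exponentially small fibres

For $m\geq 4$, let $G_m$ be the kernel of $\mathrm{SL}_2(\mathbb Z/p^m\mathbb Z)\to\mathrm{SL}_2(\mathbb Z/p^4\mathbb Z)$. It has order $p^{3(m-4)}$.

**Theorem 4.1** (Main theorem). *Let $p$ be a prime, let $K\ge32$, and let $G=G_{204pK}$. Then*
$$\beta(G)\le\exp\bigl(-|G|^{1/(700p)}\bigr).$$
*Consequently, for fixed $p$, the minimum of $\beta(G)$ over $p$-groups of order at most $p^n$ is $\exp(-p^{\Theta(n)})$.*

Write $\mathfrak g=\mathfrak{sl}_2(\mathbb Z_p)$, with its usual basis $\mathsf h,\mathsf e,\mathsf f$. The map $Y\mapsto\exp(p^4Y)$ induces a bijection $\mathfrak g/p^{m-4}\mathfrak g\to G_m$. Thus a uniform element of $G_m$ corresponds to a uniform $Y$.

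We first show that words can imitate Lie polynomials, and then construct a Lie polynomial with a rare value.

### 4.1. From Lie polynomials to words

In the next statement, the number of variables has no effect on the modulus. This is what allows exponentially many variables in a small group.

**Proposition 4.2.** *Let $\Lambda$ be a Lie polynomial in $N$ variables, of degree at most $D$, with coefficients in $p^{-D}\mathbb Z_p$. Suppose that $\Lambda(\mathfrak g^N)\subseteq\mathfrak g$. Then there is a word $w$ such that, for all $Y_1,\dots,Y_N\in\mathfrak g$,*
$$w\bigl(\exp(p^4Y_1),\dots,\exp(p^4Y_N)\bigr)\equiv1+p^{11D}\Lambda(Y_1,\dots,Y_N)\pmod{p^{12D}}.$$

*Proof.* Work in the ring of noncommutative power series over $\mathbb Q_p$ in $X_1,\dots,X_N$. For $h\ge2$, let $\mathcal A_h$ consist of the series without constant term in which every coefficient of degree $l$ has valuation at least $h-2l$. Then $X_i\in\mathcal A_2$ and $\mathcal A_h\mathcal A_{h'}\subseteq\mathcal A_{h+h'}$, so $1+\mathcal A_h$ is a group. Since $v(n!)\le n-1$, the maps $\exp$ and $\log$ are inverse bijections between $\mathcal A_h$ and $1+\mathcal A_h$.

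Let $b$ be an iterated group commutator of weight $j$ in the elements $\exp X_i$, and let $\bar b$ be the corresponding Lie monomial. By (2.1), $b\in1+\mathcal A_{2j}$, and $b-1$ begins with $\bar b$ in degree $j$. For nonzero $\lambda\in\mathbb Z_p$, the power $b^\lambda=\exp(\lambda\log b)$ therefore satisfies
$$b^\lambda\in1+\mathcal A_{2j+v(\lambda)},\qquad b^\lambda=1+\lambda\bar b+(\text{terms of degree}>j).\tag{4.1}$$

Put $c=3D$. The Lie polynomial $\widetilde\Lambda(X)=p^{5D}\Lambda(p^{-4}X)$ has coefficients in $\mathbb Z_p$, so
$$u=\exp\bigl(p^{2c}\widetilde\Lambda\bigr)\in1+\mathcal A_{2c}.$$
We construct $w_1,\dots,w_{c+1}\in1+\mathcal A_{2c}$, each a product of powers $b^\lambda$, such that $w_j^{-1}u-1$ has no terms of degree less than $j$.

Start with $w_1=1$. Given $w_j$ with $j\le c$, let $E$ be the part of degree $j$ of $w_j^{-1}u-1$. It is also the part of degree $j$ of $\log(w_j^{-1}u)$, so it is a Lie polynomial by the Baker–Campbell–Hausdorff theorem. Its coefficients as an associative polynomial have valuation at least $2(c-j)$.

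The Lyndon basis of the free Lie algebra is unitriangular with respect to the associative monomials [Re, Chapter 5]. Hence $E=\sum_b\lambda_b\bar b$ with $v(\lambda_b)\ge2(c-j)$. By (4.1), the element $w_{j+1}=w_j\prod_b b^{\lambda_b}$ has the required properties.

Now substitute $X_i=p^4Y_i$. A term of degree $l$ in an element of $\mathcal A_h$ becomes a matrix divisible by $p^{h+2l}$. So the substitution converges and respects products, $\exp$ and $\log$. The series $w_{c+1}^{-1}u-1$ lies in $\mathcal A_{2c}$ and has only terms of degree greater than $c$. Its value is therefore divisible by $p^{4c}=p^{12D}$. The value of $u$ is
$$\exp\bigl(p^{11D}\Lambda(Y)\bigr)\equiv1+p^{11D}\Lambda(Y)\pmod{p^{12D}}.$$

Finally, replace each exponent $\lambda_b$ in $w_{c+1}$ by an integer congruent to it modulo $p^{12D}$. This gives an ordinary word with the same values modulo $p^{12D}$. ∎

### 4.2. Scalar multiplication in $\mathfrak{sl}_2$

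**Lemma 4.3.** *For $A,B\in\mathfrak g$ put $q(A,B)=-\det[A,B]$. There is a Lie polynomial $\Omega(A,B,Z)$ with integer coefficients, of degree four in $(A,B)$ and linear in $Z$, such that $\Omega(A,B,Z)=8\,q(A,B)\,Z$ on $\mathfrak{sl}_2(\mathbb Q_p)$.*

*Proof.* We claim that
$$\sum_{\text{cyclic}}[A_1,[[A_2,A_3],Z]]=4\operatorname{tr}(A_1[A_2,A_3])\,Z,$$
where the sum is over cyclic permutations of $A_1,A_2,A_3$. Both sides are alternating and trilinear in the $A_i$, so it suffices to take $(A_1,A_2,A_3)=(\mathsf h,\mathsf e,\mathsf f)$. The left side is then the Casimir operator $(\operatorname{ad}\mathsf h)^2+2\operatorname{ad}\mathsf e\operatorname{ad}\mathsf f+2\operatorname{ad}\mathsf f\operatorname{ad}\mathsf e$ applied to $Z$. This equals $8Z$, as does the right side.

Now take $(A_1,A_2,A_3)=([A,B],A,B)$, and use $\operatorname{tr}(V^2)=-2\det V$ for traceless $V$. ∎

### 4.3. Proof of the main theorem

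Define
$$a(y)=\sum_{j=K}^{2K-1}\binom{2K-1}{j}y^j(1-y)^{2K-1-j},\qquad\theta(x)=a(x^{p-1}).$$
The polynomial $a$ is divisible by $y^K$. By the binomial theorem, $1-a$ is divisible by $(1-y)^K$. So $\theta$ is an integer polynomial of degree less than $2pK$, with $\theta(1)=1$, and for $x\in\mathbb Z_p$,
$$\theta(x)\equiv\begin{cases}1&\text{if $x$ is a unit},\\0&\text{otherwise}\end{cases}\pmod{p^K}.$$

Let $N=p^{K-1}$. Take variables $A_i,B_i$ for $0\le i\le N$, write $q_i=q(A_i,B_i)$, and consider
$$\Lambda=\Bigl(\sum_{i=1}^N\theta(q_i)\Bigr)\,\theta(q_0)\,[A_0,B_0].$$
This function takes values in $\mathfrak g$. By repeated use of Lemma 4.3, it is given by a Lie polynomial of degree at most $16pK+2$ whose denominators divide $8^{4pK}$. Proposition 4.2 therefore applies with $D=17pK$. Let $w$ be the resulting word, evaluated in $G=G_{12D}$.

When every $A_i=\mathsf e$ and every $B_i=\mathsf f$, we have $q_i=1$ and $\Lambda=p^{K-1}\mathsf h$. Let $g$ be the corresponding value of $w$, so that $P_w(g)>0$.

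Suppose that some other input also gives $g$. Then
$$\Lambda\equiv p^{K-1}\mathsf h\not\equiv0\pmod{p^K}.$$
This forces $q_0$ to be a unit, so $[A_0,B_0]\not\equiv0\pmod p$. Let $S$ be the number of units among $q_1,\dots,q_N$. Then
$$S\,[A_0,B_0]\equiv p^{K-1}\mathsf h\pmod{p^K},$$
and hence $v(S)=K-1$. Since $0\le S\le p^{K-1}$, it follows that $S=N$. In other words, *all* of $q_1,\dots,q_N$ are units.

The $q_i$ are independent, and $q_i$ is not a unit when $A_i\equiv0\pmod p$. Therefore
$$P_w(g)\le(1-p^{-3})^N\le\exp(-p^{K-4}).$$
On the other hand, $|G|\le p^{36D}=p^{612pK}$, and $612K/700\le K-4$ for $K\ge32$. This proves the first assertion.

For the second, take $K$ as large as possible subject to $612pK\le n$, and use Corollary 3.2 for the opposite bound. ∎

## 5. Small fibres in class two

The groups of Section 4 have unbounded class and exponent. We now turn to the smallest class in which the conjecture could fail.

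**Theorem 5.1** (Class two). *For every prime $p$ there are arbitrarily large $p$-groups $G$, of class two and Jennings length two, with*
$$\beta(G)\le\begin{cases}|G|^{-2+o(1)}&\text{if }p=2,\\|G|^{-4/3+o(1)}&\text{if $p$ is odd}.\end{cases}$$
*The small fibre belongs to a product of commutators in distinct variables.*

By Corollary 3.2, all groups of Jennings length two satisfy $\beta(G)\ge|G|^{-2}$. So for $p=2$ the exponent is optimal.

### 5.1. From equations to groups

Let $R$ be even, and let $U,V$ be $T\times R$ matrices of unknowns over $\mathbb F_p$. Call an equation *admissible* if it sets to zero a linear combination of the entries of $U$, $V$ and $S=UV^{\mathsf T}$.

**Lemma 5.2.** *Suppose that a system of $m$ admissible equations has only the solution $U=V=0$. Then there is a group $G$ of order $p^{2(R+T)+R^2+m}$, of class two and Jennings length two, in which a product of $R/2$ commutators has a nonempty fibre of density at most $p^{-2RT}$.*

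*Proof.* Write a square matrix of size $R+T$ in blocks as
$$\begin{pmatrix}Q&V^{\mathsf T}\\U&S\end{pmatrix},$$
with $Q$ of size $R$. Let $\lambda$ be the linear map that sends this matrix to the list consisting of $Q$ and the $m$ linear combinations in the system. Define a group structure on $\mathbb F_p^{R+T}\times\mathbb F_p^{R+T}\times\mathbb F_p^{R^2+m}$ by
$$(x,y,z)(x',y',z')=\bigl(x+x',\;y+y',\;z+z'+\lambda(xy'^{\mathsf T})\bigr).$$
The commutator of these two elements is $(0,0,\lambda(xy'^{\mathsf T}-x'y^{\mathsf T}))$, and $(x,y,z)^p=(0,0,\binom p2\lambda(xy^{\mathsf T}))$. It follows that $\Gamma_2$ is nontrivial and central, and that $\Gamma_3=1$.

A product of $R/2$ commutators in distinct variables takes the value $(0,0,\lambda(XY^{\mathsf T}))$, where $X$ and $Y$ are independent uniform $(R+T)\times R$ matrices. Let $X_0,Y_0$ be their first $R$ rows, and $X_1,Y_1$ their remaining rows. The blocks of $XY^{\mathsf T}$ are
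$$Q=X_0Y_0^{\mathsf T},\qquad U=X_1Y_0^{\mathsf T},\qquad V=Y_1X_0^{\mathsf T},\qquad S=X_1Y_1^{\mathsf T}.$$

Condition on $X_0,Y_0$ with $Q$ equal to the identity matrix. Then $U$ and $V$ are independent and uniform. Also $Y_0^{\mathsf T}X_0$ is the identity, so $S=UV^{\mathsf T}$. The $m$ linear combinations therefore all vanish with conditional probability exactly $p^{-2RT}$. Take the fibre on which $Q$ is the identity and they all vanish. ∎

### 5.2. Proof of Theorem 5.1

We need a system with substantially fewer equations than its $2RT$ unknowns. The idea is to determine each row of $U$ from left to right and each row of $V$ from right to left. When two rows reach the same column, only one term of their inner product is left.

Take $T=R^2$. Whenever $1\le a<b\le T$ and $i=b-a\le R$, match $U_{ai}$ with $V_{bi}$. Call this the *pair* $(a,b)$, and call $a+b$ its *time*. Each entry lies in at most one pair, and there are at most $RT$ pairs.

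The unmatched entries are the $U_{ai}$ with $a+i>T$ and the $V_{bi}$ with $b\le i$. There are $R(R+1)$ of them, and we include equations setting them all to zero.

We claim that if all entries in pairs of time less than $a+b$ also vanish, then
$$S_{ab}=U_{ai}V_{bi}\qquad(i=b-a).\tag{5.1}$$
Indeed, for $j<i$ the entry $U_{aj}$ lies in a pair of time $2a+j<a+b$. For $j>i$ the entry $V_{bj}$ is unmatched or lies in a pair of time $2b-j<a+b$. So only the $i$th term of $\sum_jU_{aj}V_{bj}$ remains.

*The case $p=2$.* For each pair impose
$$S_{ab}+U_{ai}+V_{bi}=0.$$
Over $\mathbb F_2$, the equation $xy+x+y=0$ forces $x=y=0$. By (5.1) and induction on time, the only solution of the system is $U=V=0$. The number of equations is at most $R^3+O(R^2)$.

*The case of odd $p$.* Fix a nonsquare $\nu\in\mathbb F_p$. For each pair impose $U_{ai}=V_{bi}$. Group the pairs of each time two by two, and for each such couple $(a,b),(a',b')$ impose
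$$S_{ab}-\nu S_{a'b'}=0.$$
At most one pair of each time is left over, and for it impose $S_{ab}=0$. By (5.1), these equations become $x^2-\nu y^2=0$ and $x^2=0$ once the earlier entries vanish. Induction on time again gives $U=V=0$. There are at most $2T$ times, so the number of equations is at most $\tfrac32R^3+O(R^2)$.

Lemma 5.2 now gives a nonempty fibre of density at most $p^{-2R^3}$. The group has order at most $p^{R^3+O(R^2)}$ in the first case and $p^{3R^3/2+O(R^2)}$ in the second. Let $R\to\infty$. ∎

## 6. The fibre of the identity

The word in Section 4 is trivial whenever $q_0$ is not a unit, so its identity fibre is large. To make that fibre small, we use a group in which all the terms being added point in the same central direction.

**Theorem 6.1** (The identity fibre). *For every prime $p$ there are a constant $c_p>0$ and arbitrarily large $p$-groups $G$ with*
$$\alpha(G)\le\exp\left(-\exp\left(c_p\frac{\sqrt{\log|G|}}{(\log\log|G|)^2}\right)\right).$$

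### 6.1. From forms to words

In terms of the $3\times3$ matrix units, put
$$X=E_{12}+E_{23},\qquad X'=E_{12}-E_{23},\qquad Z=E_{31},\qquad W=E_{21}-E_{32},$$
and let $H=\operatorname{diag}(1,-2,1)$ and $H'=\operatorname{diag}(1,0,-1)$. These matrices come from the twisted affine algebra $A_2^{(2)}$, but we need only the following direct computations:
$$\begin{gathered}[X,Z]=W,\quad[X,W]=H,\quad[X',W]=H',\quad[Z,W]=0,\\ [H,X]=3X',\quad[H,X']=3X,\quad[H,Z]=0.\end{gathered}\tag{6.1}$$

For $R=\mathbb Z/p^m\mathbb Z$, let $G(R,c)$ be the group of matrices over $R[t]/(t^{c+1})$ that are congruent modulo $t^2$ to $1+t(aX+bZ)$ for some $a,b\in R$. It is a $p$-group of order $|R|^{9c-7}$.

Write $g\sim t^jM$ if $g\equiv1+t^jM\pmod{t^{j+1}}$. By (2.1), if $g\sim t^iM$ and $g'\sim t^jM'$, then $(g,g')\sim t^{i+j}[M,M']$. If $i=j$, then also $gg'\sim t^i(M+M')$.

A *block* is a triple of variables $A,B,C$. If their linear terms are $a_jX+b_jZ$ for $j=1,2,3$, put
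$$\phi=a_3(a_1b_2-a_2b_1).$$
For a uniformly random block, $\phi\equiv0\pmod p$ with probability
$$1-(1-p^{-1})^2(1-p^{-2})\le p^{-1/4}.\tag{6.2}$$
For $p=2$ and $p=3$ the left side is $13/16$ and $49/81$, and for $p\ge5$ it is at most $2/p+1/p^2$.

**Proposition 6.2.** *Let $F\in\mathbb Z[x_1,\dots,x_N]$ be homogeneous of degree $d\geq1$. There is a word $w_F$ in $N$ blocks such that, in every $G(R,c)$,*
$$w_F\sim t^{3d}\,3^{d-1}F(\phi_1,\dots,\phi_N)\,H_d,$$
*where $H_d=H$ for odd $d$ and $H_d=H'$ for even $d$. If all $\phi_i=0$, then $w_F\equiv1\pmod{t^{4d-1}}$.*

*Proof.* For the $i$th block put $y_i=(A_i,B_i)$ and $h_i=(C_i,y_i)$. By (6.1), $y_i\sim t^2(a_1b_2-a_2b_1)W$, with the coefficients of that block, and $h_i\sim t^3\phi_iH$.

To the monomial $x_{i_1}\cdots x_{i_d}$ assign the word
$$\bigl((h_{i_d},(\dots,(h_{i_2},C_{i_1})\dots)),\;y_{i_1}\bigr).$$
By (6.1), its term in degree $3d$ is $3^{d-1}\phi_{i_1}\cdots\phi_{i_d}H_d$, and it has no nonconstant terms of lower degree. If all $\phi_i=0$, then all $h_i\equiv1\pmod{t^4}$, so this word is $1$ modulo $t^{4(d-1)+3}$. Let $w_F$ be the product of these words, each raised to the coefficient of its monomial in $F$. ∎

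### 6.2. Forms with no primitive zero

Call an integer form $F$ *$K$-anisotropic* if $F(x)\not\equiv0\pmod{p^K}$ whenever $x\in\mathbb Z_p^N$ has a unit coordinate. Put $\ell=p^3(p-1)$.

**Lemma 6.3** (after [AK]). *Suppose there is a $K$-anisotropic form of degree $d$ in $M$ variables. Then there is a $(K+8Md)$-anisotropic form of degree $\ell(6M-1)d$ in $p^{2M}-1$ variables.*

*Proof.* Let $S_m=\sum_ix_i^{\ell m}$, where the sum is over $p^{2M}-1$ variables. For $0\le j<M$ put
$$F_j=S_{2M+j}\,S_{4M-1-j}.$$
These forms all have degree $\ell(6M-1)$. We claim that if $x$ has a unit coordinate, then some $F_j(x)$ has valuation less than $8M$.

Suppose not. Then there is a set $\mathcal M$ of $M$ integers in $[2M,4M)$ with $S_m\equiv0\pmod{p^{4M}}$ for all $m\in\mathcal M$. Put
$$c_m=\prod_{m'\in\mathcal M\setminus\{m\}}\frac{m'}{m'-m}.$$
By Lagrange interpolation, $\sum_mc_mQ(m)=Q(0)$ for every polynomial $Q$ of degree less than $M$. The denominator of $c_m$ divides $(m-2M)!\,(4M-1-m)!$, which divides $(2M-1)!$. Hence $v(c_m)\ge-2M$.

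If $x_i$ is a unit, then $x_i^\ell=1+y$ with $v(y)\ge4$, and
$$\sum_mc_mx_i^{\ell m}=\sum_{j\ge0}y^j\sum_mc_m\binom mj\equiv1\pmod{p^{2M}}.$$
Here the terms with $0<j<M$ vanish, and those with $j\ge M$ have valuation at least $2M$. If $x_i$ is not a unit, then every $c_mx_i^{\ell m}$ has valuation at least $2M$.

Summing over $i$, the number of unit coordinates is congruent to $\sum_mc_mS_m\equiv0$ modulo $p^{2M}$. But that number lies strictly between $0$ and $p^{2M}$. This proves the claim.

Now substitute $F_0,\dots,F_{M-1}$ into the given form. By homogeneity, the result has valuation less than $d\min_jv(F_j(x))+K$, which is less than $8Md+K$. ∎

### 6.3. Proof of Theorem 6.1

Implied constants in this proof may depend on $p$. The form $\sum_{i=0}^{m-1}p^ix_i^m$ is $m$-anisotropic, since its nonzero terms have distinct valuations modulo $m$.

Apply Lemma 6.3 to it, and then apply the lemma again with $M=p^{2m}-1$. We obtain a $K$-anisotropic form $F$ of degree $d$ in $N=p^{2M}-1$ variables, where $d\ge M$ and $d,K=O(Mm^2)$.

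Take $G=G(\mathbb Z/p^{K+d}\mathbb Z,\,3d)$. The matrix $H_d$ has an entry equal to $1$, and $v(3^{d-1})<d$. So $w_F=1$ implies $F(\phi)\equiv0\pmod{p^K}$, and hence that every $\phi_i$ is divisible by $p$. By (6.2),
$$\alpha(G)\le p^{-N/4}.$$

Thus $\log\log(1/\alpha(G))=\Omega(M)$. On the other hand, $M\le\log_p|G|=O(M^2m^4)$. The lower bound here gives $m=O(\log\log|G|)$, and the upper bound then gives $M=\Omega\bigl(\sqrt{\log|G|}/(\log\log|G|)^2\bigr)$. ∎

## 7. Future directions

The main remaining gap concerns the identity. The largest value of $\log\log(1/\alpha(G))$ among groups of order at most $p^n$ lies between $n^{1/2-o(1)}$ and $O(n)$ for infinitely many $n$. By Proposition 6.2, lower bounds on $\alpha$ limit the number of variables of a $K$-anisotropic form. Closing the gap is therefore connected with the quantitative side of Artin's problem on zeros of $p$-adic forms.

In class two and for odd $p$, the best exponent lies between $4/3$ and $2$, by Theorem 5.1 and [CIT]. Lemma 5.2 gives a concrete route to improving the lower end: find admissible systems with a unique solution and fewer equations.

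Finally, consider groups of a fixed exponent. Corollary 3.2 gives them the bound $|G|^{-O(\log|G|)}$. Is there a polynomial bound? The examples in the appendix do not answer this, because their exponent grows with their class.

## Appendix A. Tightness in exponent $p$

Corollary 3.2 gives $\alpha(G)\ge\beta(G)\ge p^{-n^2}$ for groups of order $p^n$ and exponent $p$. This is optimal up to an absolute constant in the exponent.

**Theorem A.1.** *Let $m\ge1$, and let $p>12m$ be prime. The group $G=G(\mathbb F_p,12m-2)$ has exponent $p$ and order $p^n$ with $n=108m-25$. It satisfies $\alpha(G)\le p^{-n^2/16000}$.*

*Proof.* The exponent is $p$ because $(1+tM)^p=1+t^pM^p=1$.

For $3m\le d<4m$, let $F_d$ be an integer lift of the norm form of $\mathbb F_{p^d}/\mathbb F_p$. It has degree $d$, has $d$ variables, and has no nontrivial zero modulo $p$. Let $w$ be the product of the words $w_{F_d}$, taken on disjoint sets of blocks.

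If all the $\phi$ belonging to $F_d$ vanish, then $w_{F_d}=1$ in $G$, because $4d-1\ge12m-1$. Otherwise $w_{F_d}$ has a nonzero leading term in degree $3d\le12m-3$. These degrees are distinct for different $d$, so the lowest such term survives in the product. Hence $w=1$ exactly when $\phi$ vanishes on every block.

There are at least $3m^2$ blocks, so (6.2) gives $P_w(1)\le p^{-3m^2/4}\le p^{-n^2/16000}$. ∎
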